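\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}\\}

\begin{document}

\title[Vorticity alignment at a single time]{Vorticity alignment at a single time and the lifespan of large Navier-Stokes flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract} We study the Navier-Stokes equations in $\R^3$, and in $\R^3_+$ with the no-slip condition. Suppose that the direction of the \emph{initial} vorticity is uniformly continuous where the vorticity is large. We prove that the lifespan is bounded below in terms of the energy, the threshold and the modulus of continuity alone. Hence continuous alignment along one sequence of times excludes blow-up, with no Type I assumption. In $\R^3$ we also solve the Cauchy problem for arbitrarily large vorticity measures in the critical Morrey class that are almost parallel at small scales. The solution is global if they are almost parallel at all scales. This covers $C^1$ vortex filaments of any circulation. The proofs rest on a Morrey estimate for almost planar flows and on a Liouville theorem for the linearisation around planar flows with measure data.

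\section{Introduction}

We consider the Navier-Stokes equations
\begin{equation}\label{NS}
\partial_tu-\Delta u+u\cdot\nabla u+\nabla\pi=0,\quad \dv u=0,\quad u|_{\partial\Omega}=0,\quad u(\cdot,0)=u_0,
\end{equation}
where $\Omega$ is $\R^3$ or $\R^3_+=\{x_3>0\}$. We write $\omega=\curl u$ and $\xi=\omega/|\omega|$.

Constantin and Fefferman \cite{CF} discovered that a solution in $\R^3$ cannot blow up while $\xi$ remains Lipschitz, up to sign, in the region of large vorticity. Beir\~ao da Veiga and Berselli \cite{BB} lowered the requirement to H\"older continuity of exponent $\frac12$. For $d>0$ and a continuous function $\eta$ with $\eta(0)=0$, the \emph{continuous alignment condition} on a vorticity field reads
\begin{equation}\label{CA}\tag{CA}
|\xi(x)-\xi(y)|\le\eta(|x-y|)\quad\text{whenever }|\omega(x)|>d\text{ and }|\omega(y)|>d.
\end{equation}
If \eqref{CA} holds at all times, it excludes blow-up under the Type I bound $|u|\le C/\sqrt{T-t}$. This is due to Giga and Miura \cite{GM} in $\R^3$, and to Giga, Hsu and Maekawa \cite{GHM} in $\R^3_+$. Barker and Prange \cite{BP} localised these results. They also showed that in $\R^3$, still under the Type I bound, it suffices to impose \eqref{CA} along a sequence of times.

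Each of these theorems assumes something about the unknown solution on a whole interval ending at the potential blow-up time. Our main result shows that a hypothesis on the initial data is enough.

\begin{theorem}\label{T1}
Let $\Omega=\R^3$ or $\R^3_+$, and fix $E$, $d$ and $\eta$. There exist $T_*,K>0$, depending only on $E,d,\eta$, with the following property. If $u_0\in H^1_0(\Omega)$ is divergence-free, $\|u_0\|_{L^2}\le E$ and $\curl u_0$ satisfies \eqref{CA}, then the strong solution of \eqref{NS} exists on $[0,T_*]$ and $|u|\le K/\sqrt t$ there.
\end{theorem}

\begin{theorem}\label{T2}
Suppose that a strong solution in $\R^3$ or $\R^3_+$ blows up at a finite time $T^*$. Then for every $d$ and $\eta$, condition \eqref{CA} fails at every time sufficiently close to $T^*$.
\end{theorem}

Behind these statements is a scale-invariant result that allows both orientations of the vorticity. For $1\le p<\infty$ set
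\[
[f]_p=\sup_{x\in\R^3,\,r>0}\Big(\frac1r\int_{B(x,r)}|f|^p\Big)^{1/p},\qquad [f]_{p,B}=[f\one_B]_p .
\]
The norm $[\cdot]_1$ extends to measures and is critical for the vorticity. Given $\rho\in(0,\infty]$, we call $\omega_0$ \emph{$(\ep,\rho)$-aligned} if for each $x_0\in\R^3$ there is a unit vector $e(x_0)$ with
\[
[\omega_0\times e(x_0)]_{1,B(x_0,\rho)}\le\ep .
\]

\begin{theorem}\label{T3}
For every $M\ge1$ there exist $\ep,c>0$ with the following property. Let $\omega_0$ be a divergence-free, $(\ep,\rho)$-aligned measure on $\R^3$ with $[\omega_0]_1\le M$. Then \eqref{NS} has a smooth mild solution on $\R^3\times(0,c\rho^2)$ with initial vorticity $\omega_0$, and $|u|\le CM/\sqrt t$ with $C$ universal. If $\rho=\infty$, the solution is global.
\end{theorem}

\begin{remark}
Theorem \ref{T3} gives a local solution for any finite union of disjoint embedded closed $C^1$ filaments, with arbitrary circulations. It gives a global solution for countably many filaments that are Lipschitz graphs over a common axis, provided the slopes are small in terms of the sum of the absolute circulations. Such filaments may have corners and may intersect.
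\end{remark}

\begin{remark}
Theorem \ref{T1} is not a small data result. Take a closed vortex tube of large circulation whose radius near one point is $(z^2+a^2)^{s}$, where $z$ is the axial coordinate and $s>\frac12$. As $a\to0$, the energy and a H\"older modulus of $\xi$ stay bounded. Yet the Reynolds number is large at all scales down to the neck.
\end{remark}

\subsection{Comparison with previous literature}
Theorem \ref{T2} is related to the criteria above as Seregin's theorem \cite{Se} is related to the $L^\infty_tL^3_x$ criterion: information along one sequence of times suffices. Compared with the time-slice theorem of \cite{BP}, it needs no Type I bound and holds with a no-slip wall. It is, however, global in space, while the hypothesis of \cite{BP} is local.

Lei, Ren and Tian \cite{LRT} proved interior regularity without a Type I bound when the large vorticity stays in a fixed double cone throughout a space-time cylinder. Their observation that such confinement bounds the vorticity flux is behind Step 1 of Lemma \ref{kin}.

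Giga and Miyakawa \cite{GMi} solved \eqref{NS} when $[\omega_0]_1$ is small. For large measures, the planar problem was solved in \cite{GMO,GW,GG}, and the circular filament in \cite{GS}. Bedrossian, Germain and Harrop-Griffiths \cite{BGH} treated small critical perturbations of one straight filament globally, and one smooth closed filament locally, with uniqueness in suitable classes. In Theorem \ref{T3} the cross-section is an arbitrary measure and only continuity of the direction is used. We do not address uniqueness.

\subsection{Scale-invariant estimates and rigidity}
We follow the solution as long as $\sqrt t|u|\le K$ and $u$ is almost planar at the scale $\sqrt t$. The difficulty is that arbitrarily many dyadic time scales may elapse, and a small loss at each would be fatal. Two results prevent such losses from accumulating.
\begin{enumerate}
\item The stretching term is small, and it is also a divergence. Using the second fact at early times gives a uniform Morrey bound (Proposition \ref{morrey}). As in the planar theory \cite{GMO,GG}, the tool is the H\"older continuity of a drift-diffusion kernel.
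\item An almost planar flow with planar data is exactly planar (Proposition \ref{rigid}). Two rescalings reduce this to the weighted $L^2$ stability of the Oseen vortex, due to Gallay and Wayne \cite{GW}. The fact that bounded vertical frequencies act like the zero frequency as $t\to0$ is also central in \cite{BGH}.
\end{enumerate}
A blow-up argument in the spirit of \cite{GM}, carried out near the initial time, then closes the estimates. At the wall, \eqref{CA} and the no-slip condition force the data to be small in the critical norm.

\subsection{Outline}
Section \ref{S2} proves the Morrey estimate and Section \ref{S3} the rigidity result. Section \ref{S4} contains the a priori bound. The three theorems are deduced in Section \ref{S5}.

\subsection{Notation and standard facts}
Functions on $\R^3_+$ are extended by zero. We put $B(r)=B(0,r)$ and $[f]_\infty=\|f\|_{L^\infty}$. The norms $[\cdot]_p$ satisfy H\"older's inequality and $[k*f]_p\le\|k\|_{L^1}[f]_p$. If $f$ is independent of $x_3$, then $[f]_p\simeq\|f\|_{L^p(\R^2)}$.

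Let $k_t=(|x|^2+t)^{-3/2}$. Bounding $k_t$ by a sum of averages over the balls $B(2^j\sqrt t)$ gives
\begin{equation}\label{smooth}
[k_t*f]_m\le Ct^{\frac1m-\frac1\ell}[f]_\ell,\qquad 1\le\ell<m\le\infty .
\end{equation}
The kernel of $e^{t\Delta}\mathbb P\dv$, where $\mathbb P$ is the Leray projector, is bounded by $C(|x|^2+t)^{-2}$.

Let $\cB f=\curl(-\Delta)^{-1}f$ and $If=|x|^{-2}*f$, so that $|\cB f|\le I|f|$. By \cite{Ad,ChF},
\begin{equation}\label{CZ}
[If]_q+[\nabla\cB f]_p\le C_p[f]_p,\qquad 1<p<2,\quad \tfrac1q=\tfrac1p-\tfrac12 .
\end{equation}
If $\dv u=0$ in $B(3)$, then $h=u-\cB(\omega\one_{B(3)})$ is harmonic there, and
\begin{equation}\label{harm}
\|h\|_{C^1(B(2))}\le C\|u\|_{L^1(B(3))}+C\|\omega\|_{L^1(B(3))}.
\end{equation}
We use Serrin's interior estimate \cite{Sr} in the following form. If a solution satisfies $|u|\le A/r$ in $Q=B(x,r)\times(t-r^2,t]$, then
\begin{equation}\label{serrin}
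|\nabla^ju(x,t)|\le C(j,A)\,r^{-j}\sup_Q|u| .
\end{equation}

A flow is \emph{planar} if $\partial_3u=0$ and $u_3=0$. For a unit vector $e$ we measure the defect of planarity by
\[
D_eu=|\partial_eu|+|\nabla(u\cdot e)| .
\]
Since $\omega\times e=\partial_eu-\nabla(u\cdot e)$, splitting $\omega$ along $e$ gives
\begin{equation}\label{stretch}
|\omega\cdot\nabla u|\le C|\nabla u|\,D_eu .
\end{equation}

We make a priori estimates for two types of solutions.
\begin{itemize}
\item[(A)] Strong solutions $u\in C([0,T^*);H^1_0(\Omega))$. Their energy is nonincreasing, and $t^{1/4}\|u(t)\|_{L^\infty}$ is bounded near $t=0$.
\item[(B)] Bounded mild solutions in $\R^3$ with $u_0=\cB\omega_0$, where $\omega_0$ is a mollified divergence-free measure with $[\omega_0]_1<\infty$. By \eqref{CZ} and Gronwall's lemma, $\|\nabla u\|_{L^\infty}$ and $[u]_m$, $m>2$, are bounded on compact subintervals of $[0,T^*)$.
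\end{itemize}
In both cases $u$ is continuous in $L^\infty$ for $t>0$, and can be continued as long as it stays bounded.

\section{Scale-invariant estimates for almost planar flows}\label{S2}

In this section $C$, $c$ and $\alpha$ may depend on $K\ge1$.

\begin{lemma}\label{drift}
Let $\dv b=0$ and $|b|\le K/\sqrt t$ on $\R^3\times(0,T]$. There is $\alpha>0$ such that the fundamental solution $\Gamma(x,t;y,s)$ of $\partial_t+b\cdot\nabla-\Delta$ satisfies
\[
\Gamma+\min(s,t-s)^{\frac12}\Big(\frac ts\Big)^{\alpha}|\nabla_y\Gamma|\le\frac C{(t-s)^{3/2}}\,e^{-c\frac{|x-y|^2}{t-s}} .
\]
\end{lemma}

\begin{proof}
Since $\int_s^t\|b\|_{L^\infty}\le2K\sqrt{t-s}$, the bound on $\Gamma$ is the Gaussian estimate for divergence-free drifts \cite{CL}. For fixed $(x,t)$, the function $\phi(y,s)=\Gamma$ solves
\[
\mathcal P\phi:=(\partial_s+b\cdot\nabla+\Delta)\phi=0 .
\]
The interior gradient estimate at the scale $\frac12\min(s,t-s)^{1/2}$ gives the claim with $\alpha=0$. It remains to gain a power of $s/t$ when $s\le t/4$.

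Let $Z_R=B(y_0,R)\times(0,R^2)$ and $L=21K$. We claim that
\begin{equation}\label{osc}
\osc_{Z_R}\phi\le(1-c)\osc_{Z_{2LR}}\phi .
\end{equation}
After an affine change of $\phi$, we may assume that $0\le\phi\le1$ in $Z_{2LR}$ and $\phi(y_0,4R^2)\ge\frac12$. For $s\ge R^2$ the drift is at most $K/R$. Harnack's inequality therefore gives $\phi(\cdot,2R^2)\ge c_1$ on $B(y_0,LR)$. The function
\[
g=\sqrt{|y-y_0|^2+R^2}+2K(\sqrt2R-\sqrt s)+3(2R^2-s)/R
\]
satisfies $\mathcal Pg\le0$. By comparison, $\phi\ge c_1(1-g/(LR))$ in $B(y_0,LR)\times(0,2R^2)$. Thus $\phi\ge c_1/2$ in $Z_R$, which proves \eqref{osc}.

For $s\le t/2$ we have $\phi\le Ct^{-3/2}$. Iterating \eqref{osc} and applying the gradient estimate gives $|\nabla\phi|\le Cs^{-1/2}(s/t)^{2\alpha}t^{-3/2}$ for $s\le t/4$ and some $\alpha>0$. Take the geometric mean with the bound for $\alpha=0$.
\end{proof}

From now on we fix
\[
\gamma=\min\big(\tfrac\alpha2,\tfrac16\big),\qquad \tfrac1p=1-\gamma,\qquad \tfrac1q=\tfrac12-\gamma .
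\]
Then $1<p\le\frac65$ and $2<q\le3$. The quantities $t^\gamma[u]_q$ and $t^\gamma[\nabla u]_p$ are scale-invariant.

\begin{proposition}\label{morrey}
Given $K,M\ge1$, there exist $\delta_1,\Lambda>0$ with the following property. Let $u$ be a solution of type \textup{(A)} or \textup{(B)} on $[0,T]$, and let $r_0>0$. Put $\mathcal D=\R^3$ if $\Omega=\R^3$. Otherwise put $\mathcal D=\{x_3>\frac12\}$ and suppose $T\le\frac1{16}$. Assume that
\[
\sqrt t|u|\le K\ \text{ in }\Omega,\qquad t\min_{|e|=1}D_eu\le\delta_1\ \text{ in }\mathcal D,\qquad\sup_x[\omega_0]_{1,B(x,3r_0)}\le M,
\]
and that
\begin{equation}\label{top}
(T/r_0^2)^\gamma\sup_{x,\,t\le T}r_0^{-2}\|u(t)\|_{L^1(B(x,3r_0))}\le1 .
\end{equation}
Then, for $t\le T$ and $B(x,4r_0)\subset\mathcal D$,
\[
t^\gamma\big([u(t)]_{q,B(x,r_0/2)}+[\nabla u(t)]_{p,B(x,r_0/2)}\big)\le\Lambda .
\]
\end{proposition}

\begin{proof}
For $r\le r_0$, let $\Psi(r)$ be the supremum of $t^\gamma[\omega(t)]_{p,B(x,r)}$ over $t\le T$ and $B(x,4r)\subset\mathcal D$. This function is bounded, because $\nabla u$ is bounded in $L^2$ or in $L^\infty$.

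\step{Step 1: short times}
Take such a ball and rescale it to $B(1)$. Consider rescaled times $t\le\tau$, with $\tau<1$ to be chosen. Let $N$ be the supremum of $t^\gamma[\nabla u(t)]_{p,B(2)}$ over these times. Take $\chi\in C_0^\infty(B(2))$ with $0\le\chi\le1$ and $\chi=1$ on $B(1)$. Then
\[
(\partial_t+u\cdot\nabla-\Delta)(\chi\omega)=\chi\,\omega\cdot\nabla u+(u\cdot\nabla\chi+\Delta\chi)\omega-2\partial_j(\omega\,\partial_j\chi).
\]
We estimate the terms of Duhamel's formula in $[\cdot]_p$, using Lemma \ref{drift} with $b=u$.

By \eqref{smooth}, the initial data contribute at most $CMt^{-\gamma}$. The last two terms contribute at most
\[
CN\int_0^t\min(s,t-s)^{-\frac12}s^{-\gamma}\,ds\le CN\sqrt\tau\,t^{-\gamma}.
\]
We split the stretching term at $s=\lambda t$, where $\lambda\le\frac14$. By \eqref{stretch}, the times $s\ge\lambda t$ contribute at most
\[
C\delta_1N\int_{\lambda t}^ts^{-1-\gamma}ds\le C\delta_1\lambda^{-\gamma}Nt^{-\gamma}.
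\]
For $s<\lambda t$ we write $\chi\,\omega\cdot\nabla u=\partial_j(\chi\omega_ju)-(\omega\cdot\nabla\chi)u$. The second piece is of the kind already treated. Since $\alpha\ge2\gamma$, the first contributes at most
\[
CN\int_0^{\lambda t}s^{-\frac12}\Big(\frac st\Big)^\alpha s^{-\frac12-\gamma}\,ds\le C\lambda^\gamma Nt^{-\gamma}.
\]
Altogether,
\begin{equation}\label{onestep}
t^\gamma[\omega(t)]_{p,B(1)}\le CM+C(\sqrt\tau+\lambda^\gamma+\delta_1\lambda^{-\gamma})N .
\end{equation}

\step{Step 2: iteration}
Cover $B(3)$ by a fixed number of balls of radius $\frac1{10}$ with centres in $B(3)$. Then \eqref{CZ}, \eqref{harm} and \eqref{top} give
\[
N\le C\Psi(r/10)+C(r_0/r)^3 .
\]
Choose $\tau$ and $\lambda$, and then $\delta_1$, so small that $\Psi(r/10)$ enters \eqref{onestep} with a coefficient at most $10^{-4}$. For rescaled times $t\ge\tau$, \eqref{serrin} gives $|\omega|\le C/t$, so the left side of \eqref{onestep} is at most $C/\tau$. Hence
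\[
\Psi(r)\le CM+C(r_0/r)^3+10^{-4}\Psi(r/10).
\]
Since $\Psi$ is bounded, iteration yields $\Psi(r_0)\le CM$. One more use of \eqref{CZ}, \eqref{harm} and \eqref{top} finishes the proof.
\end{proof}

\section{Rigidity of flows with planar data}\label{S3}

Fix $K,M,\Lambda$ and $\gamma,p,q$ as above; constants may now depend on them. Let $\cS$ be the class of solutions on $\R^3\times(0,1]$ of
\begin{equation}\label{mild}
u(t)=e^{t\Delta}\cB\omega_0-\int_0^te^{(t-s)\Delta}\mathbb P\dv(u\otimes u)\,ds,
\end{equation}
with $\omega_0$ a divergence-free measure, such that
\begin{equation}\label{class}
[\omega_0]_1\le M,\qquad\sqrt t|u|\le K,\qquad t^\gamma([u]_q+[\nabla u]_p)\le\Lambda .
\end{equation}
This class is invariant under rotations and under the zooms $u\mapsto\lambda u(x_0+\lambda x,\lambda^2t)$, $\lambda\le1$. Its elements satisfy, in the sense of distributions,
\begin{equation}\label{vort}
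\partial_t\omega-\Delta\omega=-\curl\dv(u\otimes u),\qquad\omega|_{t=0}=\omega_0 .
\end{equation}

\begin{lemma}\label{comp}
Let $u_n$ be Navier-Stokes solutions in $B(R_n)\times(0,1]$, with $R_n\to\infty$. Suppose they satisfy \eqref{vort}, and \eqref{class} with the norms restricted to $B(R_n)$. Then there is $u\in\cS$ such that, along a subsequence, $\omega_{0,n}\rightharpoonup\omega_0$ as measures and $u_n(t)\to u(t)$ in $C^\infty_{loc}$ for every $t\in(0,1]$.
\end{lemma}

\begin{proof}
By \eqref{serrin} and \eqref{vort}, a subsequence of $\omega_n$ converges locally uniformly for $t>0$, with all spatial derivatives. For fixed $t$, any limit point of $u_n(t)$ is divergence-free, has the limiting curl and has finite $[\cdot]_q$ norm. The difference of two such fields is harmonic, hence zero. So $u_n(t)$ converges.

On each fixed ball, $\int|u_n(t)|^2\le Ct^{-2\gamma}$, which is integrable in time. Thus \eqref{vort} passes to the limit. By uniqueness for the heat equation among tempered distributions, the two sides of \eqref{mild} have the same curl. Both are divergence-free with finite $[\cdot]_q$ norm, so they coincide.
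\end{proof}

We use the following theorem of Gallagher and Gallay \cite{GG}; see \cite{GMO} for existence and \cite{CL} for the bound. For each finite measure $\mu$ on $\R^2$, the planar vorticity equation has exactly one solution $W\in C((0,1];L^1\cap L^\infty)$ that is bounded in $L^1$ and tends weakly to $\mu$ as $t\to0$. Its velocity satisfies $\sqrt t|U|\le C_0|\mu|(\R^2)$, with $C_0\ge1$ universal. For $\mu=a\delta_0$ it is the Oseen vortex
\[
W=\frac atG\Big(\frac x{\sqrt t}\Big),\qquad G(y)=\frac1{4\pi}e^{-|y|^2/4}.
\]

Every planar $U\in\cS$ is one of these solutions. Indeed, $\omega_0=\mu e_3$ with $|\mu|(\R^2)\le[\omega_0]_1$. Since $p'=1/\gamma\ge q$, we have
\[
\|UW\|_{L^1}\le\|U\|_{L^{p'}}\|W\|_{L^p}\le Ct^{-1/2}.
\]
The curl of \eqref{mild} then shows that $W$ is bounded and continuous in $L^1$. In particular,
\begin{equation}\label{planar}
\sqrt t|U|\le C_0[\omega_0]_1\qquad\text{for planar }U\in\cS .
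\end{equation}

\subsection{The linearised equation}
For $u\in\cS$ consider
\begin{equation}\label{lin}
v(t)=-\int_0^te^{(t-s)\Delta}\mathbb P\dv(u\otimes v+v\otimes u)\,ds .
\end{equation}
A solution is \emph{admissible} if $N_\infty(v)=\sup_tt\|v\|_{L^\infty}$ and $N_p(v)=\sup_tt^\gamma[v]_p$ are finite. These norms scale like $\nabla u$.

\begin{lemma}\label{linest}
An admissible solution satisfies $N_p(v)\le CN_\infty(v)$ and $t^{1+j/2}|\nabla^jv|\le C_jN_\infty(v)$.

Suppose that $u_n\to u$ as in Lemma \ref{comp}, with $u_n\in\cS$, and that $v_n$ is admissible for $u_n$ with $N_\infty(v_n)\le1$. Then a subsequence of $v_n$ converges locally uniformly on $\R^3\times(0,1]$ to an admissible solution for $u$.
\end{lemma}

\begin{proof}
For $\kappa>0$, let $u^\sharp$ be the restriction of $u(s)$ to $\{|u|>\kappa/\sqrt s\}$. Then
\[
[u^\sharp]_p\le(\kappa/\sqrt s)^{1-q/p}[u]_q^{q/p}\le C_\kappa s^{\frac12-\gamma}.
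\]
Hence $[\,|u||v|\,]_p\le(\kappa N_p+C_\kappa N_\infty)s^{-\frac12-\gamma}$. Inserting this in \eqref{lin} gives $N_p\le C\kappa N_p+C_\kappa N_\infty$, and we take $\kappa$ small.

The derivative bounds and equicontinuity in time follow in the usual way by restarting \eqref{lin} at time $t/2$ and using \eqref{serrin}. By \eqref{smooth}, the times $s<\tau\le t/2$ contribute at most $Ct^{-\frac12-\frac1p}\tau^{\frac12-\gamma}$ to $|v_n(t)|$. For $s\ge\tau$ we pass to the limit by dominated convergence.
\end{proof}

\begin{lemma}\label{oseen}
If $U\in\cS$ is an Oseen vortex, possibly zero, then every admissible solution $v$ independent of $x_3$ vanishes.
\end{lemma}

\begin{proof}
We work in $\R^2$ and write $v_h=(v_1,v_2)$. Let $f=v_3$ with $k=2$, or $f=\partial_1v_2-\partial_2v_1$ with $k=3$. Then $|f|\le Ct^{-k/2}$ and
\begin{equation}\label{feq}
\partial_tf+U\cdot\nabla f-\Delta f=g,
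\end{equation}
where $g=0$ if $k=2$ and $g=-v_h\cdot\nabla W$ if $k=3$. In both cases $|g|\le Ct^{-1-k/2}e^{-|x|^2/(5t)}$.

\step{Step 1: Gaussian decay}
By \eqref{lin}, the extension of $v$ by zero to $t<0$ solves the linearised system in distributions across $t=0$. In the annulus $\frac12<|x|<2$, the drift $U$ extends smoothly to $t\le0$ and $g$ is bounded. Moreover, $v$ is bounded in $L^1_{t,x}$ there. Interior parabolic regularity for \eqref{feq} makes $f$ H\"older continuous of exponent $\frac12$ in time near $|x|=1$, with $f=0$ for $t\le0$.

The rescalings $\lambda^2v(\lambda x,\lambda^2t)$ satisfy the same bounds on their intervals of definition. Therefore
\begin{equation}\label{flat}
|f|\le Ct^{\frac12}|x|^{-k-1}\qquad\text{for }|x|\ge8\sqrt t .
\end{equation}
The drift annihilates radial functions. In the region $|x|\ge8\sqrt t$, the functions
\[
\psi_1=t^{-k/2}e^{-|x|^2/(5t)},\qquad\psi_2=t^{\frac14}|x|^{-k-1}
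\]
satisfy $(\partial_t-\Delta)\psi_1\ge\psi_1/t$ and $(\partial_t-\Delta)\psi_2\ge0$.

Fix $A$ large and let $\kappa>0$. The inequality $|f|\le A\psi_1+\kappa\psi_2$ holds on $|x|=8\sqrt t$. By \eqref{flat} it also holds for small $t$, and $f\to0$ at spatial infinity. By the maximum principle it holds throughout the region. Letting $\kappa\to0$, we obtain $|f|\le C\psi_1$ everywhere.

\step{Step 2: vanishing moments}
We have $\|\,|U||v|\,\|_{L^1}\le\|U\|_{L^{p'}}\|v\|_{L^p}\le Ct^{-1/2}$. By \eqref{lin}, $f(t)$ is therefore a sum of derivatives of order $k-1$ of integrable functions. Its Fourier transform is smooth by Step 1, so it vanishes to order $k-1$ at the origin. Thus the moments of $f$ of order at most $k-2$ are zero.

\step{Step 3: weighted energy}
Write $f=t^{-k/2}Z(y,\tau)$, with $y=x/\sqrt t$ and $\tau=\log t$. Let $\mathcal L=\Delta+\frac12y\cdot\nabla+1$, and let $V[Z]$ be the planar velocity with vorticity $Z$. Then
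\[
\partial_\tau Z=\mathcal LZ+(\tfrac k2-1)Z-aV[G]\cdot\nabla Z-a\one_{k=3}V[Z]\cdot\nabla G .
\]
By Step 1 and interior estimates, $Z$ and its derivatives are bounded in $X=L^2(G^{-1}dy)$, uniformly in $\tau\le0$.

As in \cite{GW}, the last two terms are orthogonal to $Z$ in $X$. For the first, this is because $V[G]$ is azimuthal. For the second, $\nabla G=-\frac12yG$, and $\int Z\,y\cdot V[Z]\,dy=0$ by the antisymmetry of the Biot-Savart kernel.

The operator $\mathcal L$ is self-adjoint in $X$, with eigenvalue $-j/2$ on the derivatives of $G$ of order $j$. Step 2 thus gives $\langle\mathcal LZ,Z\rangle_X\le-\frac{k-1}2\|Z\|_X^2$. Hence $\frac d{d\tau}\|Z\|_X^2\le-\|Z\|_X^2$. Since $Z$ is bounded as $\tau\to-\infty$, it vanishes. Finally $v=0$, because $v_h$ is divergence-free, curl-free and in $L^p$.
\end{proof}

\begin{proposition}\label{liouville}
If $U\in\cS$ is planar, then every admissible solution of \eqref{lin} with $u=U$ vanishes.
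\end{proposition}

\begin{proof}
Suppose $v\ne0$. Equation \eqref{lin} commutes with convolution in $x_3$. Convolving with a suitable band-limited Schwartz function, we may assume by Bernstein's inequality that
\[
\|\partial_3v(t)\|_{L^\infty}\le C_v\|v(t)\|_{L^\infty},
\]
and still $v\neq0$.

Let $m_n=\sup_{t\le1/n}t\|v(t)\|_{L^\infty}$. If $m_n$ were zero, Gronwall's lemma would give $v=0$. So we can choose $x_n$ and $t_n\le1/n$ with $t_n|v(x_n,t_n)|\ge m_n/2>0$. Set
\[
U_n=\sqrt{t_n}\,U(x_n+\sqrt{t_n}x,t_nt),\qquad v_n=\frac{t_n}{m_n}v(x_n+\sqrt{t_n}x,t_nt).
\]
Then $N_\infty(v_n)\le1$, $|v_n(0,1)|\ge\frac12$ and $t|\partial_3v_n|\le C_v\sqrt{t_n}$. Lemmas \ref{comp} and \ref{linest} produce a planar $U_\infty\in\cS$ and a nonzero admissible solution independent of $x_3$.

The initial vorticity of $U_\infty$ is a limit of zooms of the finite measure $\mu$. If the horizontal part of $x_n$ tends to infinity, this limit is zero. Otherwise we may assume that it converges to some $x_*$. Since $|\mu|(B(x_*,r)\setminus\{x_*\})\to0$ as $r\to0$, the limit is then a multiple of one Dirac mass. Hence $U_\infty$ is a translate of an Oseen vortex, which contradicts Lemma \ref{oseen}.
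\end{proof}

\subsection{The nonlinear statement}

\begin{proposition}\label{rigid}
There is $\delta_2>0$ with the following property. If $u\in\cS$ and a unit vector $e$ satisfy $\omega_0\times e=0$ and $tD_eu\le\delta_2$, then $D_eu=0$.
\end{proposition}

\begin{proof}
We may take $e=e_3$. Since $\omega_0$ is divergence-free, it is independent of $x_3$, and $\cB\omega_0$ is planar. Differentiating \eqref{mild} shows that $\partial_3u$ is an admissible solution of \eqref{lin}.

Suppose there were such solutions $u_n$ with $\sup tD_{e_3}u_n\to0$ and $\partial_3u_n\neq0$. Put $v_n=\partial_3u_n/N_\infty(\partial_3u_n)$. After zooming, we may assume that $N_\infty(v_n)\le1$ and $|v_n(0,1)|\ge\frac12$. Lemmas \ref{comp} and \ref{linest} give $U\in\cS$ with $D_{e_3}U=0$, together with a nonzero admissible solution. As $[U]_q<\infty$, the flow $U$ is planar. This contradicts Proposition \ref{liouville}. Thus $\partial_3u=0$ if $\delta_2$ is small.

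Now $u_3$ is a passive scalar in the plane, so its $L^{q/2}(\R^2)$ norm is nonincreasing. By \eqref{mild},
\[
\|u_3(t)\|_{L^{q/2}}\le C\int_0^t(t-s)^{-\frac12}s^{-2\gamma}ds,
\]
which tends to zero with $t$. Hence $u_3=0$.
\end{proof}

\section{The a priori bound in the whole space and the half-space}\label{S4}

We normalise the alignment radius to $10$.

\begin{proposition}\label{main}
For every $M\ge1$ there is $\ep>0$ with the following property. Let $u$ be a solution of type \textup{(A)} or \textup{(B)} whose initial vorticity is $(\ep,10)$-aligned.
\begin{itemize}
\item In case \textup{(A)}, assume $\|u_0\|_{L^2}\le E$ and $[\omega_0]_{1,B(x,10)}\le M$ for all $x$. If $\Omega=\R^3_+$, assume also that $[\omega_0]_{1,B(x,10)}\le\ep$ when $|x_3|\le10$.
\item In case \textup{(B)}, assume $[\omega_0]_1\le M$.
\end{itemize}
Then $u$ exists and satisfies $\sqrt t|u|\le2C_0M$ up to a time $T_0>0$. This time depends only on $M$ and, in case \textup{(A)}, on $E$. In case \textup{(B)}, \eqref{class} holds on $(0,T_0]$ with constants depending only on $M$.
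\end{proposition}

\begin{proof}
Set $K=2C_0M$. Take $\gamma,\delta_1,\Lambda$ from Section \ref{S2}, then $\delta_2$ from Proposition \ref{rigid}, and put $\delta=\min(\delta_1,\delta_2)$. A small constant $\sigma=\sigma(M)<1$ will be fixed below.

\step{Step 1: setting up the contradiction}
Define
\begin{gather*}
Q_1(t)=K^{-1}\sqrt t\,\|u(t)\|_{L^\infty},\qquad Q_3(t)=\sigma^{-1}\sqrt t\sup_{x_3\le3}|u(x,t)|,\\
Q_2(t)=\delta^{-1}\sup_{x_0}\sup_{x\in B(x_0,10)}\Big(1-\frac{|x-x_0|}{10}\Big)\,t\,D_{e(x_0)}u(x,t).
\end{gather*}
In the half-space we restrict $x$ to $x_3\ge2$ in $Q_2$. In the whole space we omit $Q_3$. By \eqref{serrin}, these functions are continuous and tend to zero as $t\to0$.

Again by \eqref{serrin}, if $\sigma$ is small and $Q_3\le1$ up to a time $t\le\frac1{16}$, then
\begin{equation}\label{buffer}
tD_eu\le\delta\qquad\text{for all }e\text{ and }\tfrac12\le x_3\le\tfrac52 .
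\end{equation}
Suppose that $\max_jQ_j\le1$ on $(0,T]$. Then $t\min_eD_eu\le\delta_1$ in $\mathcal D$, by taking $x_0=x$ in $Q_2$ and by \eqref{buffer}.

In case (A), Proposition \ref{morrey} applies with $r_0=\frac1{10}$, provided $T$ is small in terms of $E$. In case (B) it applies with every large $r_0$. Indeed, choose $m>2$ with $1-\frac2m<2\gamma$. Since $[u]_m$ is bounded, the left side of \eqref{top} is $O(r_0^{1-2/m-2\gamma})$. So \eqref{class} holds on $(0,T]$ in case (B).

It therefore suffices to show that $\max_jQ_j<1$ up to a time $T_0$ as in the statement. If this fails for every $\ep$, we find solutions $u_n$ with $\ep_n\to0$, and first times $t_n\to0$ at which $\max_jQ_j=1$. In case (A) we may take $t_n$ as small as we wish in terms of $E_n$. Choose $j$ with $Q_j(t_n)=1$, and a point $x_n$ at which the expression defining $Q_j(t_n)$ is at least $\frac34$. For $j=2$, let $x_{0,n}$ be the corresponding centre. We may assume that $j$ and $\Omega$ do not depend on $n$.

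\step{Step 2: the points stay away from the wall}
Let $\Omega=\R^3_+$, and drop the index on $u_n$. By \cite[Theorem 1.5]{KLLT}, the Green tensor of the Stokes system in $\R^3_+$ satisfies
\[
|\mathcal G(x,y,t)|+\sqrt t\,|\nabla_y\mathcal G(x,y,t)|\le Ck_t(x-y).
\]
Hence
\begin{equation}\label{green}
|u(t)|\le Ck_t*|u_0|+C\int_0^t(t-s)^{-\frac12}k_{t-s}*|u(s)|^2\,ds .
\end{equation}
For centres $z$ with $0\le z_3\le1$, set
\[
Y(t)=\sup_{s\le t}\sup_zs^{\frac38}[u(s)\one_{\{x_3<1\}}]_{8,B(z,1)} .
\]
This function is continuous and tends to zero as $t\to0$.

In the layer $1\le x_3\le3$, we interpolate between Proposition \ref{morrey} and $Q_3\le1$, using $[f]_8\le[f]_q^{q/8}[f]_\infty^{1-q/8}$ and $q\le3$. A covering argument gives
\begin{equation}\label{eight}
[u(s)]_{8,B(z,2)}\le C\big(Y(s)+\sigma^{\frac58}\big)s^{-\frac38},\qquad s\le t_n .
\end{equation}
Evaluate \eqref{green} in $B(z,1)$. The part of the convolutions coming from outside $B(z,2)$ is at most $C(E_n+E_n^2)$. Inside $B(z,2)$, \eqref{harm} gives
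\[
|u_0|\le I\nu+C(1+E_n),\qquad\nu=|\omega_0|\one_{B(z,3)},\qquad[\nu]_1\le\ep_n .
\]
By \eqref{CZ} and \eqref{smooth},
\[
[k_t*I\nu]_8\le C[k_t*\nu]_{8/5}\le C\ep_nt^{-3/8}.
\]
Since $\int_{B(x,r)}I\nu\le C\ep_nr^2$, we also have $k_t*I\nu\le C\ep_nt^{-1/2}$. The constant term costs a factor $\log(1/t)$.

For the quadratic term we use \eqref{eight}, and \eqref{smooth} with $\ell=4$ and $m=8$ or $\infty$. We obtain, for $t\le t_n$,
\[
Y(t)+\sqrt t\sup_{x_3<1}|u(x,t)|\le C\ep_n+C(1+E_n^2)t^{\frac14}+C\big(Y(t)+\sigma^{\frac58}\big)^2,
\]
where $C$ depends only on $M$.

Fix $\sigma$ so small that also $4C\sigma^{5/4}\le\sigma/4$. For large $n$, the right side is at most $\sigma/2$ as long as $Y\le\sigma^{5/8}$. By continuity, this bound holds up to $t_n$. Thus $\sqrt t|u|\le\sigma/2$ for $x_3<1$, and so $(x_n)_3\ge1$.

\step{Step 3: zooming in}
In either domain, consider $\sqrt{t_n}\,u_n(x_n+\sqrt{t_n}x,t_nt)$. By Proposition \ref{morrey} and Lemma \ref{comp}, a subsequence converges to some $u\in\cS$. We may assume that $e(x_n)\to e$. The alignment of the data gives $\omega_0\times e=0$.

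The bound $Q_2\le1$ with centre $x_n$, together with \eqref{buffer} in the half-space, gives $tD_eu\le\delta_2$. By Proposition \ref{rigid} and \eqref{planar},
\begin{equation}\label{limit}
D_eu=0,\qquad|u(0,1)|\le C_0[\omega_0]_1\le K/2,
\end{equation}
and $u=0$ if $\omega_0=0$.

\step{Step 4: obtaining the contradiction}
If $j=1$, then $|u(0,1)|\ge3K/4$, which contradicts \eqref{limit}.

If $j=3$, then $(x_n)_3\le3$. The smallness of the data near the wall gives $\omega_0=0$, whereas $|u(0,1)|\ge3\sigma/4$.

If $j=2$, recall from \eqref{serrin} that $t_n|\nabla u_n(x_n,t_n)|\le C$. The weight $1-|x_n-x_{0,n}|/10$ is therefore bounded below. We may assume that $e(x_{0,n})\to e'$. Then $\omega_0\times e'=0$ and $D_{e'}u(0,1)>0$. In particular $u\ne0$, so $\omega_0\neq0$ and $e'=\pm e$. This contradicts \eqref{limit}.
\end{proof}

\section{Continuous alignment and proofs of the main theorems}\label{S5}

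The next lemma is kinematic: it does not use the equation.

\begin{lemma}\label{kin}
Let $u_0$ be as in Theorem \ref{T1}. There are $M,\rho_0>0$, depending only on $E,d,\eta$, such that $[\omega_0]_{1,B(x,\rho_0)}\le M$ for all $x$.

For every $\ep>0$ there is $\rho=\rho(\ep,E,d,\eta)\le\rho_0$ such that $\omega_0$ is $(\ep,\rho)$-aligned. If $\Omega=\R^3_+$, one can also ensure that $[\omega_0]_{1,B(x,\rho)}\le\ep$ whenever $|x_3|\le\rho$.
\end{lemma}

\begin{proof}
We drop the index $0$ on $u$ and $\omega$. The zero extension of $u$ lies in $H^1(\R^3)$, and its curl is the zero extension of $\omega$. Let $\eta^*(r)=\sup_{[0,r]}\eta$. For each ball $B(x,r)$ there is a unit vector $e$ such that
\begin{equation}\label{point}
\big|\omega-|\omega|e\big|\le\eta^*(2r)|\omega|+2d\qquad\text{in }B(x,r).
\end{equation}
Indeed, take the direction at a point of the ball where $|\omega|>d$, or any $e$ if there is no such point.

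\step{Step 1: the flux bound}
Choose $\rho_0$ with $\eta^*(12\rho_0)\le\frac1{10}$. We claim that, for $r\le R\le\rho_0$,
\begin{equation}\label{flux}
\frac1r\int_{B(x,r)}|\omega|\le\frac C{R^2}\|u\|_{L^1(B(x,6R))}+CdR^2 .
\end{equation}
Use coordinates $y=(y_h,y_3)$ centred at $x$, in which \eqref{point} holds on $B(6R)$ with $e=e_3$. There $|\omega|\le2\omega_3+5d$. Multiplying by a cut-off function and integrating $\omega_3$ by parts gives
\begin{equation}\label{big}
\int_{B(5R)}|\omega|\le CR^{-1}\|u\|_{L^1(B(6R))}+CdR^3 .
\end{equation}
Let
\[
\phi=\min\big((y_3+2r-|y_h|)_+,4r\big).
\]
Let $\chi(y_3)$ equal $1$ for $y_3\le R$ and $0$ for $y_3\ge2R$, with $0\le\chi\le1$ and $|\chi'|\le C/R$. Then $\chi\phi$ is supported in $B(5R)$.

The shell $\{0<\phi<4r,\ y_3<2R\}$ contains $B(r)$ and has volume at most $CrR^2$. In this shell, $\omega\cdot\nabla\phi\ge\frac12|\omega|-3d$. Since $\int\omega\cdot\nabla(\chi\phi)=0$, we get
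\[
\frac12\int_{B(r)}|\omega|\le CdrR^2+\frac{Cr}R\int_{B(5R)}|\omega| .
\]
With \eqref{big}, this proves \eqref{flux}.

Taking $R=\rho_0$ gives the first assertion, with $M=C(1+E\rho_0^{-1/2}+d\rho_0^2)$. Then \eqref{point} gives
\[
[\omega\times e]_{1,B(x,\rho)}\le\eta^*(2\rho)M+Cd\rho^2,
\]
which is the alignment.

\step{Step 2: smallness near the wall}
Suppose the last assertion fails. Then there are fields $u_n$, with the same $E,d,\eta$, and balls $B(x_n,r_n)$ such that
\[
h_n:=\max(r_n,|(x_n)_3|)\to0,\qquad\int_{B(x_n,r_n)}|\omega_n|\ge\ep r_n .
\]
Set $\tilde u_n(y)=h_nu_n(x_n'+h_ny)$, where $x_n'$ is the projection of $x_n$ on the wall. By Step 1, along a subsequence $\curl\tilde u_n\rightharpoonup\tilde\omega$ with $[\tilde\omega]_1\le M$.

Apply \eqref{harm} at the scale $\rho_0$. After rescaling, the harmonic part is $O(h_n)$. The Morrey bound makes the tails of the Biot-Savart integral uniformly small. Hence $\tilde u_n\to\tilde u=\cB\tilde\omega$ in $L^1_{loc}$, and $\tilde u=0$ in $\{y_3<0\}$.

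By \eqref{point} on $B(x_n',\sqrt{h_n})$, we have $\tilde\omega=\nu e$ for a unit vector $e$ and a measure $\nu\ge0$ supported in $\{y_3\ge0\}$. Since $\dv\tilde\omega=0$, the measure $\nu$ is invariant along $e$. If $\nu\ne0$, then $e$ must be horizontal, and for $y_3<0$
\[
\tilde u(y)\cdot(e\times e_3)=\frac1{4\pi}\int\frac{y_3-z_3}{|y-z|^3}\,d\nu(z)<0 .
\]
This is impossible, so $\nu=0$ and $\tilde u=0$. Now \eqref{flux} with $R=h_n$ gives $r_n^{-1}\int_{B(x_n,r_n)}|\omega_n|\to0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Take $M$ from Lemma \ref{kin}, then $\ep$ from Proposition \ref{main}, and then $\rho$ from Lemma \ref{kin}. Rescale so that $\rho$ becomes $10$. The Morrey bounds are unchanged, and the new energy depends only on $E,d,\eta$. Proposition \ref{main} applies, and we scale back.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $T_*$ correspond to $E=\|u_0\|_{L^2}$, $d$ and $\eta$. If \eqref{CA} held at a time $t>T^*-T_*$, Theorem \ref{T1} applied to $u(t)$ would continue the solution beyond $T^*$.
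\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
First let $\rho<\infty$; by scaling we may take $\rho=20$. Mollify $\omega_0$ with a nonnegative kernel at a scale tending to zero. The mollified fields have Morrey norm at most $M$ and are $(\ep,10)$-aligned.

By Proposition \ref{main}, the corresponding solutions of type (B) satisfy \eqref{class}, with $K=2C_0M$, on a common interval $(0,T_0(M)]$. After rescaling this interval to $(0,1]$, Lemma \ref{comp} gives a solution of \eqref{mild} with initial vorticity $\omega_0$. It is smooth for $t>0$, being a bounded mild solution there.

If $\rho=\infty$, the same mollified solutions satisfy these bounds for all times, since the argument applies with every finite $\rho$. We conclude by a diagonal extraction.
\end{proof}

\section{Further remarks}

The constants $\ep(M)$ and $T_*$ come from compactness arguments and are not explicit.

The orientation in \eqref{CA} is used only in Lemma \ref{kin}. In $\R^3$, Proposition \ref{main} shows that $|\xi(x)-\xi(y)|$ may be replaced by $|\xi(x)\times\xi(y)|$ in Theorem \ref{T1}, if a bound on $\sup_x[\omega_0]_{1,B(x,1)}$ is added to the hypotheses. We do not treat this unoriented condition at the wall, where the data need no longer be small.

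Barker and Prange \cite{BP} also point to two other problems in the half-space: the existence of backward self-similar singularities, and the regularity of axisymmetric flows without swirl. The results above do not settle them.

\small
\begin{thebibliography}{99}
\bibitem{Ad} D. R. Adams, A note on Riesz potentials, \emph{Duke Math. J.} 42 (1975).
\bibitem{BP} T. Barker and C. Prange, Scale-invariant estimates and vorticity alignment for Navier-Stokes in the half-space with no-slip boundary conditions, \emph{Arch. Ration. Mech. Anal.} 235 (2020); arXiv:1906.08225.
\bibitem{BGH} J. Bedrossian, P. Germain and B. Harrop-Griffiths, Vortex filament solutions of the Navier-Stokes equations, \emph{Comm. Pure Appl. Math.} 76 (2023).
\bibitem{BB} H. Beir\~ao da Veiga and L. C. Berselli, On the regularizing effect of the vorticity direction in incompressible viscous flows, \emph{Differential Integral Equations} 15 (2002).
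\bibitem{CL} E. A. Carlen and M. Loss, Optimal smoothing and decay estimates for viscously damped conservation laws, with applications to the 2-D Navier-Stokes equation, \emph{Duke Math. J.} 81 (1995).
\bibitem{ChF} F. Chiarenza and M. Frasca, Morrey spaces and Hardy-Littlewood maximal function, \emph{Rend. Mat. Appl.} 7 (1987).
\bibitem{CF} P. Constantin and C. Fefferman, Direction of vorticity and the problem of global regularity for the Navier-Stokes equations, \emph{Indiana Univ. Math. J.} 42 (1993).
\bibitem{GG} I. Gallagher and T. Gallay, Uniqueness for the two-dimensional Navier-Stokes equation with a measure as initial vorticity, \emph{Math. Ann.} 332 (2005).
\bibitem{GS} T. Gallay and V. \v{S}ver\'ak, Uniqueness of axisymmetric viscous flows originating from circular vortex filaments, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 52 (2019).
\bibitem{GW} T. Gallay and C. E. Wayne, Global stability of vortex solutions of the two-dimensional Navier-Stokes equation, \emph{Comm. Math. Phys.} 255 (2005).
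\bibitem{GHM} Y. Giga, P.-Y. Hsu and Y. Maekawa, A Liouville theorem for the planar Navier-Stokes equations with the no-slip boundary condition and its application to a geometric regularity criterion, \emph{Comm. Partial Differential Equations} 39 (2014).
\bibitem{GM} Y. Giga and H. Miura, On vorticity directions near singularities for the Navier-Stokes flows with infinite energy, \emph{Comm. Math. Phys.} 303 (2011).
\bibitem{GMi} Y. Giga and T. Miyakawa, Navier-Stokes flow in $\R^3$ with measures as initial vorticity and Morrey spaces, \emph{Comm. Partial Differential Equations} 14 (1989).
\bibitem{GMO} Y. Giga, T. Miyakawa and H. Osada, Two-dimensional Navier-Stokes flow with measures as initial vorticity, \emph{Arch. Ration. Mech. Anal.} 104 (1988).
\bibitem{KLLT} K. Kang, B. Lai, C.-C. Lai and T.-P. Tsai, The Green tensor of the nonstationary Stokes system in the half space, \emph{Comm. Math. Phys.} 399 (2023).
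\bibitem{LRT} Z. Lei, X. Ren and G. Tian, A geometric characterization of potential Navier-Stokes singularities, arXiv:2501.08976.
\bibitem{Se} G. Seregin, A certain necessary condition of potential blow up for Navier-Stokes equations, \emph{Comm. Math. Phys.} 312 (2012).
\bibitem{Sr} J. Serrin, On the interior regularity of weak solutions of the Navier-Stokes equations, \emph{Arch. Ration. Mech. Anal.} 9 (1962).
\end{thebibliography}

\end{document}
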